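\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Growth types of overlattices in automorphism groups of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of lattices containing a given cocompact tree lattice $\Gamma$ with index at most $n$. If $\Gamma$ is torsion-free and all valencies are at least $3$, this number is either bounded or of the maximal type $n^{\log n}$, and a colouring condition on the quotient graph decides which. With torsion the dichotomy fails: we obtain the five further types $\log n$, $n^{1/\log\log n}$, $n$, $n^{\log\log n}$ and $n^{\log n/(\log\log n)^{1+o(1)}}$.

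\medskip

Nous d\'eterminons le type de croissance du nombre de surr\'eseaux d'un r\'eseau cocompact sans torsion d'un arbre de valences au moins $3$. Nous construisons aussi des r\'eseaux avec torsion qui r\'ealisent cinq types interm\'ediaires.
\end{abstract}

\paragraph{Introduction.}
A cocompact lattice $\Gamma$ in the automorphism group of a locally finite tree $T$ can lie at the bottom of an infinite tower of lattices, but the number $u_\Gamma(n)$ of its overlattices of index $n$ is finite \cite{BK}. Bass and Lubotzky asked how this number grows (\cite{BL}; see also \cite[Question 42]{FHT}). Since $u_\Gamma(n)$ vanishes for most $n$, we work with
$$s_\Gamma(n)=\sum_{m\le n}u_\Gamma(m).$$
We say that $\Gamma$ has \emph{type} $f$ if $f(n)^c\le s_\Gamma(n)\le f(n)^C$ for some constants $c,C>0$ and all large $n$.

Lim \cite{L} proved that $u_\Gamma(n)\le C_0n^{C_1\log^2n}$, and gave an example with a lower bound of the form $n^{c\log n}$. Lim and Thomas \cite{LT} extended this study to polyhedral complexes. On the other hand, by Goldschmidt's theorem \cite{G}, a $(3,3)$-amalgam has only finitely many overlattices. These two behaviours are the only ones recorded in \cite{L}.

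We prove two theorems. The first determines the type of torsion-free lattices. A \emph{colouring} of a finite graph assigns colours to its vertices and oriented edges so that the colour of $e$ determines those of its origin $o(e)$ and its reverse $\bar e$, and so that vertices of the same colour are origins of equally many edges of each colour. A colouring is \emph{mixed} if neither of the following holds:
\begin{enumerate}
\item[(i)] at every vertex, the outgoing edges have distinct colours;
\item[(ii)] at every vertex, the outgoing edges have one colour and their number is prime.
\end{enumerate}

\begin{theo}\label{A}
Let $\Gamma$ be a cocompact lattice in $\Aut(T)$.
\begin{enumerate}
\item[(a)] There is a constant $C$ such that $s_\Gamma(n)\le n^{C\log n}$ for $n\ge2$.
\item[(b)] Suppose that $\Gamma$ is torsion-free and that all valencies are at least $3$. If $\Gamma\backslash T$ has a mixed colouring, then $\Gamma$ has type $n^{\log n}$. Otherwise $\Gamma$ has finitely many overlattices.
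\end{enumerate}
In particular, in (b) the type is $n^{\log n}$ unless $\Aut(T)$ is discrete or $T$ is regular or biregular with prime valencies.
\end{theo}

The second shows that much more happens in the presence of torsion.

\begin{theo}\label{B}
There are cocompact lattices $\Gamma_1,\dots,\Gamma_5$, on trees with all valencies at least $3$, such that $\Gamma_1,\dots,\Gamma_4$ have the respective types
$$\log n,\qquad n^{1/\log\log n},\qquad n,\qquad n^{\log\log n},$$
and $s_{\Gamma_5}(n)=n^{\log n/(\log\log n)^{1+o(1)}}$. The lattices $\Gamma_2$ and $\Gamma_3$ are vertex-transitive. Moreover $u_{\Gamma_1}(n)=1$ if $n$ is a power of $10200960$, and $u_{\Gamma_1}(n)=0$ otherwise.
\end{theo}

As in \cite{L}, we pass from overlattices to graphs of groups (section 1). Theorem \ref{A} is proved in sections 2.1--2.3. Its finiteness assertion needs the bound on amalgams with prime indices conjectured by Goldschmidt and Sims (see \cite{L}, \cite{PT}), and we include a proof of that bound. For Theorem \ref{B} we choose lattices whose torsion forces the stabilizers in an overlattice to be nearly products of simple groups. We then count the ways of arranging the simple factors (sections 2.4 and 2.5). The examples $\Gamma_1$, $\Gamma_3$ and $\Gamma_4$ use the known lists of primitive groups of degrees $23$, $176$ and $506$.

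\section{Preliminaries}
Throughout, $\Aut(T)$ is the full automorphism group, so inversions are allowed. Barycentric subdivision reduces this to the setting of \cite{L}. Edge stabilizers are stabilizers of oriented edges. We refer to \cite{B} and \cite{BL} for Bass--Serre theory.

\paragraph{1.1. Graphs of groups and overlattices}
A \emph{grouping} of a finite connected edge-indexed graph $(Y,i)$ is a graph of finite groups $(Y,G_\bullet)$, with injections $\alpha_e:G_e\to G_{o(e)}$ whose images have index $i(e)$. A \emph{normal family} consists of normal subgroups $K_x$ of the vertex and edge groups with $\alpha_e(K_e)=K_{o(e)}$. The grouping is \emph{faithful} if its only normal family is trivial. Equivalently, its fundamental group acts faithfully on its tree.

We call $(Y,i)$ \emph{unimodular} if there is a positive function $N$ on vertices and edges with $N(\bar e)=N(e)$ and $N(o(e))=i(e)N(e)$. If $N$ is scaled to take integer values with no common factor, then cyclic groups of orders $N(x)$ form a faithful grouping. The termwise product of faithful groupings of $(Y,i)$ and $(Y,i')$ is a faithful grouping of $(Y,ii')$.

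A graph $X$ \emph{covers} $(Y,i)$ if there is a morphism $X\to Y$ such that each vertex over $o(e)$ is the origin of exactly $i(e)$ edges over $e$. The next lemma is a form of the conjugacy theorem of Bass \cite{B}.

\begin{lem}\label{real}
Let $\Gamma$ act freely on $T$, and suppose that the finite graph $X=\Gamma\backslash T$ covers $(Y,i)$. Then the tree of any faithful grouping of $(Y,i)$ can be identified with $T$ so that the fundamental group $\Lambda$ becomes an overlattice of $\Gamma$, of index at most $|VX|\max_y|G_y|$.
\end{lem}

\begin{proof}
For each vertex $x$ of $X$, lying over $y$, take a regular $G_y$-set $\Omega_x$. For each edge $e$ at $y$, label the $i(e)$ orbits of $G_e$ on $\Omega_x$ by the edges at $x$ over $e$. Join the orbits labelled $f$ and $\bar f$ by a $G_e$-equivariant bijection. This defines a transitive action of $\Lambda$ on $\coprod_{x\mapsto y}\Omega_x$. A point stabilizer acts freely on the tree of $\Lambda$ with quotient $X$, so it can be identified with $\Gamma$ acting on $T$.
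\end{proof}

Now let $\Gamma$ be the fundamental group of a faithful grouping $(Y,\Gamma_\bullet)$. An \emph{enlargement} is a faithful grouping $G_\bullet\supset\Gamma_\bullet$ whose injections extend those of $\Gamma_\bullet$ and induce bijections $\Gamma_{o(e)}/\Gamma_e\to G_{o(e)}/G_e$. An isomorphism of enlargements is a family of group isomorphisms that commute with the injections and fix $\Gamma_\bullet$ pointwise.

\emph{The overlattices with the same orbits as $\Gamma$ on vertices and edges correspond bijectively to the isomorphism classes of enlargements.} Indeed, the stabilizers in such an overlattice of a fixed fundamental domain for $\Gamma$ form an enlargement. Conversely, the inclusion $\Gamma_\bullet\subset G_\bullet$ identifies the two trees. The index is $|G_y:\Gamma_y|$. This is a special case of the correspondence in \cite{L}.

\paragraph{1.2. Primitive local actions}
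We write $F(G)$ for the Fitting subgroup of a finite group $G$. We use two standard facts. A nonabelian simple subnormal subgroup centralizes every normal subgroup that does not contain it. If $F(G)=1$, then the socle $\soc G$ is the direct product of the simple subnormal subgroups, called \emph{components}, and it has trivial centralizer.

When a group acts on a tree, $K_j(x)$ denotes the pointwise stabilizer of the ball of radius $j$ about $x$. The following lemma is a version of the Thompson--Wielandt theorem (see \cite{vB}).

\begin{lem}\label{TW}
Let $G=G_v*_CG_w$ be a faithful amalgam of finite groups, with $C$ maximal in both factors. Either all the groups $K_3(x)$ are trivial, or there is a prime $\ell$ such that they are all $\ell$-groups and $O_\ell(C/K_1(x))\ne1$ for $x=v$ or $x=w$.
\end{lem}

\begin{proof}
We may assume $C\ne1$. If all simple subnormal subgroups of $C$ lay in $K_1(v)\cap K_1(w)$, they would generate a normal subgroup of $G$. So one of them, $P$, is not contained in $Q=K_1(v)$, say. If $P$ is nonabelian, put $O=1$. If $P$ has prime order $\ell$, then $P\le O_\ell(C)$, and we put $O=O_\ell(Q)$.

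In both cases $[P,Q]\le O$. By primitivity the centralizer of $Q/O$ in $G_v$ is transitive on $G_v/C$. Hence $KO$ is normal in $G_v$, where $K=K_2(w)$. In the first case $K$ is normal in $G$, and so is trivial. In the second case the same holds for $O^\ell(K)=O^\ell(KO)$. Finally, every $K_3(x)$ lies in a conjugate of $K$.
\end{proof}

\begin{lem}\label{comp}
Let $C$ be a maximal subgroup of a finite group $G$, with core $Q$. Suppose that $L=G/Q$ and $C/Q$ are almost simple and that $|L:\soc L|\le2$. Then $F(G)=F(C)$. If this group is trivial, then one of the following holds.
\begin{enumerate}
\item[(I)] The groups $G$ and $C$ have the same components.
\item[(II)] Besides the components of $Q$, the group $G$ has exactly one component $E\cong\soc L$, and $C$ has exactly one component $E'\cong\soc(C/Q)$. We have $E\lhd G$, $E'\lhd C$, $G=EC$ and $C_G(E)=C_C(E')=Q$. A component of $Q$ is normal in $G$ if and only if it is normal in $C$.
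\end{enumerate}
\end{lem}

\begin{proof}
Both Fitting subgroups lie in $Q$, so both equal $F(Q)$. Suppose that they are trivial and that (I) fails. Then some component of $G$ or $C$ lies outside $Q$, so $D=C_G(Q)\ne1$. As $D\cap Q=1$, the group $D$ embeds as a normal subgroup of $L$, of index at most $2$. Hence $D\cap C$ embeds as a nontrivial normal subgroup of $C/Q$. Take $E=\soc D$ and $E'=\soc(D\cap C)$. The last assertion holds because $G=EC$ and $E$ centralizes $Q$.
\end{proof}

\section{Main results}

\paragraph{2.1.}
We begin with the upper bound. We describe automorphisms by their sections, as is done for self-similar groups.

\begin{theo}\label{upper}
For every cocompact lattice $\Gamma$ in $\Aut(T)$, we have $s_\Gamma(n)\le 2^{O(\log^2n)}$.
\end{theo}

\begin{proof}
Let $D$ be a set of representatives of the $\Gamma$-orbits of vertices. For each vertex $y$ fix $\gamma_y\in\Gamma$ with $\gamma_yy\in D$. Let $\Lambda$ be an overlattice of index at most $n$. An \emph{arrow} from $x$ to $gx$ is a pair $(g,x)\in\Lambda\times D$ with $gx\in D$. The arrows form a groupoid, and together with $\Gamma$ they generate $\Lambda$.

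Let $x\in D$. Fixing vertices one at a time, in order of distance from $x$, gives a chain of subgroups from $\Lambda_x$ to $1$ with indices bounded by the largest valency. It has $O(\log n)$ proper steps. As generators of the groupoid, take a transversal for each step, and one arrow from $x$ to $x'$ whenever there is one. Every arrow is the product of one of the latter and one element from each transversal at its source. So it has a name of $O(\log n)$ bits.

Record the sizes of the transversals and the ends of the generators. For each generator $(g,x)$ and each neighbour $y$ of $x$, record $gy$ and the name of the arrow $(\gamma_{gy}g\gamma_y^{-1},\gamma_yy)$. This takes $O(\log^2n)$ bits. If each generator is known on the ball of radius $j$ about its source, then so is each named arrow, and the record gives each generator on the ball of radius $j+1$. Hence the record determines $\Lambda$.
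\end{proof}

\paragraph{2.2.}
In this section and the next, $\Gamma$ is torsion-free, all valencies of $T$ are at least $3$, and $X=\Gamma\backslash T$.

\begin{theo}\label{lower}
If $X$ has a mixed colouring, then $s_\Gamma(n)\ge n^{c\log n}$ for some $c>0$ and all large $n$.
\end{theo}

Fix a maximal tree of $Y$. A \emph{marking} of a grouping of $(Y,i)$ is a list of elements of its fundamental group, each a stable letter or an element of a vertex group. We call $(Y,i)$ \emph{rich} if there is $c>0$ such that, for all large $k$, it has $2^{ck^2}$ faithful groupings by groups of order $2^{O(k)}$, with markings of a fixed length, whose marked fundamental groups are pairwise non-isomorphic.

If $(Y,i)$ is rich and $(Y,i')$ is unimodular, then $(Y,ii')$ is rich. To see this, multiply by one faithful grouping of $(Y,i')$ and add all elements of its vertex groups to the marking. Killing them recovers the original marked group.

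\begin{lem}\label{mod}
Let $\Delta$ be a free product of finitely many cyclic groups that is not virtually cyclic. Let $1\ne\delta\in\Delta$ and let $\ell$ be a prime. There are at least $\ell^{k^2-O(k)}$ non-isomorphic irreducible $\F_\ell\Delta$-modules of dimension $O(k)$ on which $\delta$ acts nontrivially.
\end{lem}

\begin{proof}
The group $\Delta$ is virtually free and has no nontrivial finite normal subgroup. So the normal closure of $\delta$ contains an element $h\ne1$ of a free subgroup of finite index. By M.~Hall's theorem \cite{H}, $h$ belongs to a basis of a free subgroup $\Delta_0$ of finite index $m$, necessarily of rank at least $2$.

Let $h$ act on $\F_\ell^k$ as a fixed Singer cycle, and let the other basis elements act arbitrarily. The Singer cycle has centralizer of order $\ell^k-1$, so we get $\ell^{k^2-O(k)}$ non-isomorphic irreducible $\Delta_0$-modules. Each embeds in an irreducible quotient of its induced module. Such a quotient has dimension at most $mk$, so it accounts for at most $m$ of them.
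\end{proof}

A \emph{leaf} of $Y$ is a vertex that is the origin of just one edge, and its index is the index of that edge. An edge is \emph{inner} if its origin is not a leaf. Let $H_\bullet$ be the graph of groups with $\Z/d$ at each leaf of index $d$ and trivial groups elsewhere. Let $i_0$ be its index function and $\Delta$ its fundamental group.

\begin{lem}\label{rich}
Let $(Y,i)$ be unimodular, with all leaves of index at least $2$. It is rich in each of the following cases.
\begin{enumerate}
\item[(a)] Some inner edge has index greater than $1$.
\item[(b)] All inner edges have index $1$, some leaf $a$ has index $d\ge3$, and the group $\Delta'$ obtained from $\Delta$ by omitting the free factor $H_a$ is not virtually cyclic.
\end{enumerate}
\end{lem}

\begin{proof}
(b) Make $H_a$ trivial, and take an $\F_2\Delta'$-module $U$ from Lemma \ref{mod}. Then $U\rtimes\Delta'$ is the fundamental group of a graph of groups $U\rtimes H_\bullet$. Choose a linear form $\lambda\ne0$ on $U$. Replace the group at $a$ by $\langle t\rangle\rtimes U$, where $t$ has order $d$ and $u$ acts on it by the sign $(-1)^{\lambda(u)}$. A normal family is a submodule contained in $\ker\lambda$, so this grouping is faithful. Mark $t$ and the standard generators of $\Delta'$. Killing $t$ gives $U\rtimes\Delta'$, whose largest finite normal subgroup is $U$. Thus the marked group determines the module $U$.

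(a) The graph $(Y,i/i_0)$ is unimodular; let $N$ be a corresponding integer function. Let $\ell$ be a prime dividing an inner index. The vertices and edges at which the $\ell$-adic valuation of $N$ is largest form a proper subgraph. Let $R$ be a connected component of it, and let $\partial R$ be the nonempty set of edges outside $R$ with origin in $R$. These edges are inner and have index divisible by $\ell$. Put $j=\ell$ on $\partial R$ and $j=1$ elsewhere. Since $(Y,i/(i_0j))$ is unimodular, it suffices to show that $(Y,i_0j)$ is rich.

\smallskip
\emph{Case 1: $\Delta$ is not virtually cyclic.} Let $\Delta_R\le\Delta$ be the fundamental group of $(R,H_\bullet)$, and fix $e\in\partial R$. If $\partial R=\{e\}$, then $R$ contains an edge because $e$ is inner. It then contains a cycle or a leaf of $Y$, so $\Delta_R\ne1$.

Take an $\F_\ell\Delta$-module $U$ from Lemma \ref{mod} and a linear form $\lambda\ne0$ on $U$. If $\partial R=\{e\}$, choose them so that $\lambda$ is not $\Delta_R$-invariant. In $U\rtimes H_\bullet$, multiply the groups on $R$ by a group $\langle t\rangle$ of order $\ell$. Then replace $\alpha_e$ by $u\mapsto\alpha_e(u)t^{\lambda(u)}$. This is a grouping of $(Y,i_0j)$.

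Modulo $t$, a normal family gives a submodule of $U$. So a nontrivial normal family has $K_e=U$, and defines the normal subgroup $K=\{ut^{\lambda(u)}:u\in U\}$ of $(U\rtimes\Delta_R)\times\langle t\rangle$, the fundamental group over $R$. If $\partial R$ has a second edge, then $K=U$ and $\lambda=0$. Otherwise the normality of $K$ makes $\lambda$ invariant under $\Delta_R$. Both are excluded, so the grouping is faithful. Mark it as in (b).

\smallskip
\emph{Case 2: $\Delta$ is virtually cyclic.} Then $Y$ is a cycle, or a segment with two leaves of index $2$, and $\Delta$ acts on a line $L$ with quotient $Y$. The groups we use are modelled on those of \cite{Gl}, \cite{Dj} and \cite{L}.

The components of the preimage of $R$ form one $\Delta$-orbit of finite segments. Lengthen each at both ends by $k\tau$, where $\tau$ is the least translation length in $\Delta$. We get a $\Delta$-orbit $\mathcal I$ of segments of a common length $D\asymp k$. For a vertex or edge $x$ of $L$, let $\mathcal I_x$ be the set of those containing $x$. Then $|\mathcal I_x|=O(k)$. Also $|\mathcal I_{o(e)}\setminus\mathcal I_e|$ is $1$ if $e$ lies over $\partial R$, and $0$ otherwise.

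Call a pair $I,J\in\mathcal I$ \emph{thin} if $I\cap J$ is nonempty and has length at most $D/10$. Let $\mathcal K(I,J)$ be the set of segments in $\mathcal I$ that contain the $D/5$-neighbourhood of $I\cap J$. In the $\F_\ell$-space with basis $(g_I)_{I\in\mathcal I}$, choose for each thin pair a vector $c(I,J)$ supported on $\mathcal K(I,J)$, so that $c$ is antisymmetric and $\Delta$-equivariant.

There are $\asymp k$ orbits of thin pairs, and $|\mathcal K(I,J)|\asymp k$. The stabilizer of $\{I,J\}$ is trivial or is generated by a reflection $\rho$ exchanging $I$ and $J$. In the latter case the condition $\rho\,c(I,J)=-c(I,J)$ leaves a space of dimension at least $\lfloor|\mathcal K(I,J)|/2\rfloor$. So there are at least $2^{c_0k^2}$ choices of $c$, with $c_0>0$.

Define a bilinear map by $\omega(g_I,g_J)=c(I,J)$ if the pair is thin and $I$ is to the left of $J$, and by $\omega(g_I,g_J)=0$ otherwise. Let $P_x$ be the span of the $g_I$ with $I\in\mathcal I_x$. If $I,J\in\mathcal I_x$ is a thin pair and $K\in\mathcal K(I,J)$, then $K$ belongs to $\mathcal I_x$ and meets every member of $\mathcal I_x$ in length at least $D/5$. So the values of $\omega$ on $P_x$ lie in its left and right radicals. Therefore $u\cdot v=u+v+\omega(u,v)$ is a group law on $P_x$.

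This group is presented by the relations $g_I^\ell=1$ and $[g_I,g_J]=c(I,J)$ for thin pairs, all other pairs commuting. Hence $\Delta$ acts on the line of groups $(P_x)$ by $g_I\mapsto g_{\delta I}$, and the groups $P_x\rtimes\Delta_x$ form a grouping of $(Y,i_0j)$. An element of a normal family would be supported on segments containing all of $L$, so the grouping is faithful. Mark the standard generators of $\Delta$ and one $g_I$. These give every $g_J$ by conjugation, and the commutators then determine $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
A colouring of $X$ defines an edge-indexed graph $(Y,i)$ covered by the barycentric subdivision of $X$. Its vertices are the vertex colours and the sets $\{c,\bar c\}$ of edge colours. Each edge colour $c$ gives an edge from $o(c)$ to $\{c,\bar c\}$. The index at $o(c)$ is the number of edges of colour $c$ at a vertex of colour $o(c)$. The index at $\{c,\bar c\}$ is $2$ if $c=\bar c$, and $1$ otherwise. This graph is unimodular, with $1/N$ the size of the fibre, and its leaves have index at least $2$.

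We claim that some colouring gives a rich graph. Start with a mixed one, and suppose that Lemma \ref{rich}(a) does not apply. Since (i) fails, there is a leaf $a$ of index $d\ge3$. If Lemma \ref{rich}(b) does not apply either, there are three possibilities.
\begin{enumerate}
\item[(1)] $Y$ has one cycle and no leaf other than $a$.
\item[(2)] $Y$ is a tree with two other leaves, both of index $2$.
\item[(3)] $Y$ is a segment.
\end{enumerate}

In cases (1) and (2), $Y$ has a single branch vertex, which is trivalent. So $X$ has just one vertex colour besides $a$. Each vertex of this colour has one edge to colour $a$ and two edges to its own colour. Give all edges of the latter kind one colour. Lemma \ref{rich}(a) applies to the new colouring.

In case (3) the outgoing edges at each vertex of $X$ have one colour. Since (ii) fails, we may choose $a$ with $d=d_1d_2$ and $d_1,d_2\ge2$. Give the edge at $a$ index $d_1$, and join $a$ to a new leaf of index $d_2$ by an edge of index $1$ at $a$. The resulting graph is rich by Lemma \ref{rich}(a). Collapsing the new edge shows that $(Y,i)$ is rich. This proves the claim.

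By Lemma \ref{real}, each of the $2^{ck^2}$ groupings gives an overlattice of index $2^{O(k)}$. After conjugation by an element of $\Gamma$, its marked elements move a fixed vertex by a bounded distance. An overlattice of this index has only $2^{O(k)}$ such lists of elements. Hence $s_\Gamma(2^{Ck})\ge2^{ck^2-O(k)}$ for some $C$ and all large $k$.
\end{proof}

\paragraph{2.3.}
We turn to the other half of the dichotomy.

\begin{theo}\label{finite}
If $X$ has no mixed colouring, then $\Gamma$ has finitely many overlattices.
\end{theo}

We need the following bound. Step 3 of its proof is the critical pair argument of the amalgam method, which goes back to \cite{G}.

\begin{prop}\label{GS}
Let $G$ be a faithful amalgam of two finite groups over a subgroup of prime indices $p$ and $q$. Then the orders of the two groups are bounded in terms of $p$ and $q$.
\end{prop}

\begin{proof}
Let $G$ act on its tree, and put $d=\max(p,q)$. Implied constants depend only on $d$. Let $b$ be the largest integer such that $K_b(x)\ne1$ for some vertex $x$. Then $K_{b-1}(x)\ne1$ and $K_{b+1}(x)=1$ for every $x$. It suffices to bound $b$, so suppose that $b$ is large.

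\smallskip
\emph{Step 1. An element $g\in G_x\setminus K_1(x)$ acts nontrivially on $K_{j-1}(x)/K_{j+1}(x)$ for $1\le j\le b-1$. Consequently, every element of $G_o\setminus K_{b-R}(o)$ has at least $2^{R/2}$ conjugates under $G_o$.}

If $g$ acted trivially, the centralizer of this section in $G_x$ would be transitive on the neighbours $y$ of $x$. It normalizes $K_j(y)$, which lies between the two groups. So $K_j(y)\ne1$ would be normal in $G$, which is impossible.

An element of $G_o\setminus K_{b-R}(o)$ lies in $G_x\setminus K_1(x)$ for some $x$ at distance $j<b-R$ from $o$. It acts nontrivially on at least $\lfloor(b-j)/2\rfloor\ge R/2$ factors of the series $K_j(x)\ge K_{j+2}(x)\ge\cdots$. So its centralizer in $K_j(x)\le G_o$ has index at least $2^{R/2}$.

\smallskip
\emph{Step 2. We have $\log|K_{b-R}(o)|=O((R+1)^2)$ for every vertex $o$ and $0\le R\le b$.}

Choose $x_0$ with $K_b(x_0)\ne1$. By Lemma \ref{TW}, this group contains an element $z\ne1$ centralized by $K_3(x_0)$. There is a vertex $x$ at distance $b$ from $x_0$ with $z\in G_x\setminus K_1(x)$. At most $d$ conjugates of $z$ under $G_x$ generate a group $H$ transitive on the neighbours of $x$.

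Let $y$ be such a neighbour. It suffices to bound $V=K_{b-R}(y)$ for $R\le b-2$. The $V$-orbit of a vertex at distance $b$ from $x$ has at most $d^{R+1}$ points. Hence $|V:C_V(H)|\le2^{O(R+1)}$. Let $c\in G_y$ permute the neighbours of $y$ in a single cycle, and put
$$V_0=\{u\in V: c^{-f}uc^f\in C_V(H)\text{ for }0\le f\le d(R+1)\}.$$
Then $|V:V_0|\le2^{O((R+1)^2)}$. A vertex at distance $2m\le2R+2$ from $y$ has the form $gy$, where $g=c^{f_1}h_1\cdots c^{f_m}h_m$ with $h_s\in H$ and $0\le f_s<d$. For $u\in V_0$ we have $g^{-1}ug=c^{-f}uc^f\in V$, where $f=\sum f_s$. So $u$ fixes the ball of radius $b-R$ about every such vertex. Thus $V_0\le K_{b+1}(y)=1$.

\smallskip
In particular, the groups $Z(x)=K_{b-2}(x)$ have bounded order.

\smallskip
\emph{Step 3. If $Z(v)$ moves a vertex $w$, then the segment $[v,w]$ contains vertices $x,y$ at distance at least $b-2$ with $Z(x)\cap Z(y)\ne1$.}

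Among the ordered pairs $x,y$ on the segment with $Z(x)\not\le K_1(y)$, take a closest one. Its distance is at least $b-2$. By minimality $Z(x)$ fixes $y$ and $Z(y)$ fixes $x$, so $[Z(x),Z(y)]\le Z(x)\cap Z(y)$. This commutator group is nontrivial by Step 1 with $j=b-1$.

\smallskip
\emph{Step 4. For each vertex $o$ there are $t=O(\log^4b)$ and a random element $\gamma\in G$, moving $o$ by at most $t$, such that
$$\Pr(\gamma g\gamma^{-1}=g')\le2b^{-5}\qquad\text{for all }1\ne g\in K_t(o)\text{ and }g'\in G.$$}

Put $R=\lceil10\log_2b\rceil$ and $V=K_{b-R}(o)$. A nontrivial element of $V$ moves a vertex within distance $b+1$ of $o$. So it lies outside $K_{b-R}(o')$ for some $o'$ at even distance at most $R+2$ from $o$. Choosing greedily, we find $N\le\log_2|V|=O(R^2)$ elements $a_1,\dots,a_N$, each moving $o$ by at most $R+2$, such that $V\cap\bigcap_ja_j^{-1}Va_j=1$.

Let $\gamma$ be a product of $M=NR+1$ independent factors $a_jk$, with $j$ and $k\in G_o$ uniform and independent. Put $t=M(R+2)$. The successive conjugates $g=g_0,g_1,\dots,g_M$ by these factors all lie in $G_o$. If $g_s\in V$, then $g_{s+1}\notin V$ with probability at least $1/N$. So $g_0,\dots,g_{M-1}$ all lie in $V$ with probability at most $e^{-R}$.

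Otherwise, condition on the factors up to the first $s<M$ with $g_s\notin V$. By Step 1 the next element $k$ spreads $g_s$ uniformly over at least $2^{R/2}$ elements. What follows is an independent bijection. The required probability is therefore at most $e^{-R}+2^{-R/2}\le2b^{-5}$.

\smallskip
\emph{Step 5.} Take a vertex $v$, an element $1\ne z\in Z(v)$, and a vertex $u$ moved by $z$ within distance $b+1$ of $v$. Let $o\in[v,u]$ be at distance $\lfloor b/2\rfloor$ from $v$. Take $\gamma$ and $t$ from Step 4, and put $\rho=\lfloor b/2\rfloor+t+2$. The ball of radius $\rho$ about $o$ contains a set $B$ of at most $\log_2|G_o|=O(b^2)$ vertices whose pointwise stabilizer in $G_o$ is $K_\rho(o)$.

For every value of $\gamma$, the element $\gamma z\gamma^{-1}\in Z(\gamma v)$ fixes $o$ and moves the vertex $\gamma u$ of this ball. So it moves some $w\in B$. Apply Step 3 to
$$[\gamma v,w]\subset\gamma[v,o]\cup[\gamma o,o]\cup[o,w].$$
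Two consecutive pieces have total length less than $b-2$. So one of the two vertices obtained lies in the first piece and the other in the last. Thus $\gamma$ always conjugates a nontrivial element of $\bigcup_{x\in[v,o]}Z(x)$ into $\bigcup_{w\in B}\bigcup_{y\in[o,w]}Z(y)$. These sets do not depend on $\gamma$, they have sizes $O(b)$ and $O(b^3)$, and the first lies in $K_t(o)$. Step 4 gives $1\le O(b^{-1})$, which bounds $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
The orbits of an overlattice $\Lambda$ define a colouring of $X$. If it satisfies (i), then $\Lambda$ acts freely on vertices. If it satisfies (ii), then Proposition \ref{GS} applies to the subgroup of $\Lambda$ preserving the bipartition of $T$. In both cases $[\Lambda:\Gamma]\le|VX|\,|\Lambda_v|$ is bounded. Theorem \ref{upper} completes the proof.
\end{proof}

Theorem \ref{A} follows. For its last assertion, use the colouring by orbits of $\Aut(T)$.

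\paragraph{2.4.}
We now construct the lattices of Theorem \ref{B} and describe their overlattices.

Let $M=M_{23}$ be the stabilizer in $M_{24}$ of a point $\infty$. We take the following facts from \cite{At}. The group $M$ has order $10200960$ and no outer automorphisms. Its proper subgroups of index less than $506$ have index $23$ or $253$. It acts primitively on the $506$ octads avoiding $\infty$, with subdegrees $1,15,210,280$. The stabilizer of one such octad $O_1$ is $A_8$. The stabilizer of a point of $O_1$ is $M_{22}$. These two groups meet in $A_7$, which is maximal of index $176$ in $M_{22}$. Elements of $M$ of orders $5$ and $7$ have centralizers of orders $15$ and $14$, so $C_M(A_7)=1$.

Consider the primitive groups
\begin{equation}\label{list}
A_8\text{ and }S_8\text{ of degree }8,\qquad M\text{ of degrees }23\text{ and }506,\qquad M_{22}\text{ of degree }176.
\end{equation}
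By the classification of primitive groups of degree less than $1000$ \cite{DM}, the only groups properly containing one of them in $S_d$ are $A_d$, $S_d$ and, for $d=176$, the Higman--Sims group $HS$, with point stabilizer $U_3(5){:}2$. All these groups satisfy the hypothesis on $L$ in Lemma \ref{comp}.

Let $\Theta$ be the graph on $\{0,1,\dots,6\}$ in which $0$ is joined to every other vertex and the remaining edges are $15$, $16$, $24$, $26$, $34$, $35$, $36$, $45$, $46$. Its fundamental group is free of rank $9$. Each vertex is determined by its valency and the valencies of its neighbours.

Let $\Gamma_1$ be the fundamental group of the graph of groups on a $3$-cycle with vertex groups $M_{22}$, $M$, $A_8$, whose edge groups are their pairwise intersections. To obtain $\Gamma_4$, attach $\Theta$ by its vertex $0$ to the vertex carrying $M$. All groups on $\Theta$ are $M$ and all injections are the identity.

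The other three lattices have the form
$$(H\times\Phi)*_{H_1}(H_1\times\langle\sigma\rangle),\qquad\sigma^2=1,$$
where $H$ has degree $d$ and point stabilizer $H_1$. We take
$$\begin{array}{lll}
\Gamma_2:& H=S_8,\ d=8,&\Phi=\langle\phi\rangle\cong\Z/2;\\
\Gamma_3:& H=M,\ d=506,&\Phi=\langle\phi\rangle\cong\Z/2;\\
\Gamma_5:& H=S_8,\ d=8,&\Phi=\pi_1(\Theta,0).
\end{array}$$
Here $H$ is the stabilizer of a vertex $v$ and permutes $d$ edges at $v$. One of them has stabilizer $H_1$ and is inverted by $\sigma$. For $\Gamma_2$ and $\Gamma_3$ there is one more edge at $v$, inverted by $\phi$, and the tree is $(d+1)$-regular. For $\Gamma_5$ the vertex $v$ lies over $0$ in a copy of the universal cover of $\Theta$, which $H$ fixes pointwise. All five actions are faithful, and all valencies are at least $3$.

For $\Gamma_1$, $\Gamma_4$ and $\Gamma_5$, the valencies of a vertex and its neighbours determine its orbit. So every overlattice has the same orbits as the lattice, on vertices and on edges. An overlattice of $\Gamma_2$ or $\Gamma_3$ with different orbits is $2$-transitive on the neighbours of $v$, with a point stabilizer between $H$ and $S_d$. Lemma \ref{TW} then gives $K_3(v)=1$, so there are only finitely many such overlattices. \emph{It therefore suffices to count enlargements.}

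\begin{theo}\label{classify}
\begin{enumerate}
\item[(a)] The overlattices of $\Gamma_1$ and of $\Gamma_4$ correspond bijectively to the subgroups of finite index in the free groups of rank $1$ and $10$, respectively. A subgroup of index $r$ gives an overlattice of index $|M|^{r-1}$.
\item[(b)] The enlargements of $\Gamma_2$ and of $\Gamma_5$ correspond bijectively, up to isomorphism, to triples $(\Omega,\omega_0,W)$. Here $\Omega$ is a finite transitive set for $\Phi*\langle\sigma\rangle$, the point $\omega_0\in\Omega$ is fixed by $\sigma$, and $W$ is a submodule of $\F_2^\Omega$ containing the constants. The index is $(8!/2)^{|\Omega|-1}|W|/2$.
\item[(c)] The lattice $\Gamma_3$ has type $n$.
\end{enumerate}
\end{theo}

Let $\Gamma$ be one of the five lattices and $\Lambda$ an overlattice with the same orbits. Call an edge $e$ \emph{active} if $\Gamma_e\ne\Gamma_{o(e)}$. In that case $\Gamma_{o(e)}$ acts faithfully on the orbit of $e$ as one of the groups (\ref{list}). So Lemma \ref{comp} applies to $\Lambda_e<\Lambda_{o(e)}$.

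\begin{lem}\label{structure}
The vertex and edge stabilizers in $\Lambda$ have trivial Fitting subgroup, and (II) holds at every active edge. For $\Gamma_1$ and $\Gamma_4$ we have $E\cong\Gamma_{o(e)}$ and $E'\cong\Gamma_e$. Every component of a vertex stabilizer $\Lambda_y$ is normal in $\Lambda_y$ and is isomorphic to one of the groups $E$, $E'$. The group $\Gamma_y$ acts faithfully on it.
\end{lem}

\begin{proof}
By Lemma \ref{comp} all the stabilizers have the same Fitting subgroup, which is therefore trivial. Likewise, if (I) held at every active edge, they would all have the same nontrivial socle, which is impossible. This proves (II) for $\Gamma_2$, $\Gamma_3$ and $\Gamma_5$, which have one orbit of active edges.

The lattices $\Gamma_1$ and $\Gamma_4$ have four orbits of active edges, with indices $d=176,23,506,8$. In the free abelian group on the simple groups, put $\epsilon_d=0$ in case (I) and $\epsilon_d=[E]-[E']$ in case (II). Counting components around the $3$-cycle gives
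$$\epsilon_{176}+\epsilon_{23}=\epsilon_{506}+\epsilon_8.$$
Each of $HS$, $A_{176}$, $A_{23}$, $A_{506}$ could occur in only one term, so none occurs. The remaining nonzero values are, respectively,
$$[M_{22}]-[A_7],\qquad[M]-[M_{22}],\qquad[M]-[A_8],\qquad[A_8]-[A_7].$$
The equation forces all or none of them to occur. So all occur.

Let $P$ be a component of $\Lambda_y$, and walk from $y$ towards a vertex moved by $P$. The group $P$ remains a component of the successive vertex and edge stabilizers until it is the group $E$ or $E'$ of an active edge. There it is normal. Its centralizer is the core $Q$, so the corresponding stabilizer in $\Gamma$ acts faithfully on it. Normality propagates back to $y$ by Lemma \ref{comp}. Faithfulness does too, because every nontrivial normal subgroup of $\Gamma_{o(e)}$ meets $\Gamma_e$ nontrivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
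(a) Let $G$ be the vertex group of an enlargement at the vertex of the $3$-cycle carrying $M$. Its components are normal and are among $A_7$, $A_8$, $M_{22}$, $M$. As $M$ acts faithfully on each, they are all isomorphic to $M$. Since $\Aut(M)=M$, we may write $G=M^\Omega$ with the original $M$ as the diagonal.

Let $\omega_0,\omega_1\in\Omega$ be the components $E$ for the edges of index $23$ and $506$. The other two vertex groups of the cycle are
$$M_{22}\times M^{\Omega\setminus\omega_0}\qquad\text{and}\qquad A_8\times M^{\Omega\setminus\omega_1}.$$
The edge between them identifies $A_7\times M^{\Omega\setminus\omega_0}$ with $A_7\times M^{\Omega\setminus\omega_1}$, fixing the diagonal $A_7$. Since $C_M(A_7)=1$, this identification is induced by a permutation of $\Omega$ taking $\omega_0$ to $\omega_1$. For $\Gamma_4$, the loops of $\Theta$ give automorphisms of $M^\Omega$ fixing the diagonal, and these too are permutations of coordinates.

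So the enlargement amounts to an action of the fundamental group of the quotient graph on the pointed set $(\Omega,\omega_0)$. Conversely, any such action defines a graph of groups containing $\Gamma_\bullet$. Its normal families correspond to the invariant subsets of $\Omega$ avoiding $\omega_0$. Hence it is faithful exactly when the action is transitive.

\smallskip
For (b) and (c), an enlargement consists of a group $G\ge H$, a subgroup $C\ge H_1$ of index $d$, an action of $\Phi$ on $G$ fixing $H$, and an action of $\sigma$ on $C$ fixing $H_1$. We claim that $\sigma(E')=E'$. Otherwise $\sigma(E')$ is a normal component of $G$, so the action of $H_1$ on $E'$ extends to a faithful action of $H$. This is impossible for $H=S_8$, $E'=A_7$ and for $H=M$, $E'=A_8$. If $H=M$ and $E'=A_{505}$, then $M$ acts on $505$ points and $H_1$ has an orbit of length $280$. But $M$ has no subgroup of index between $280$ and $505$. This proves the claim.

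Let $\Omega$ be the set of components of $G$, and put $\omega_0=E$. By the claim, $\sigma$ permutes $\Omega\setminus\omega_0$; let it fix $\omega_0$. Then $\Phi*\langle\sigma\rangle$ acts on $\Omega$. The action is transitive, since an orbit avoiding $\omega_0$ would generate a normal family. Thus
$$E^\Omega\le G\le\Aut(E)^\Omega,$$
where $\Aut(E)$ is $S_d$ or $M$, and $C$ consists of the elements whose $\omega_0$-coordinate fixes a given point. The group $W=G/E^\Omega$ is a subspace of $\F_2^\Omega$. It is the image of both $G$ and $C$, so it is invariant under both $\Phi$ and $\sigma$. When $\Phi=\langle\phi\rangle$, the group $\Phi*\langle\sigma\rangle$ is infinite dihedral, and necessarily
\begin{equation}\label{dihedral}
\Omega=\Z/r,\qquad\omega_0=0,\qquad\sigma(j)=-j,\qquad\phi(j)=1-j.
\end{equation}
In that case $W$ is an ideal of $\F_2[x]/(x^r-1)$.

\smallskip
(b) The faithful action of $H=S_8$ identifies each component with $A_8$, so that $H$ is the diagonal of $S_8^\Omega$. The group $H_1=S_7$ has trivial centralizer in $S_8$. Hence $\Phi$ and $\sigma$ act just by permuting coordinates, and the enlargement is determined by $(\Omega,\omega_0,W)$. The inclusion $H\le G$ means that $W$ contains the constants.

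Conversely, every such triple defines groups $C<G$ with the required actions. A normal family has trivial $\omega_0$-coordinate, so it is trivial by transitivity. The index is $|G|/8!$.

\smallskip
(c) An enlargement of index at most $n$ has $r=O(\log n)$. For given $r$ there are $2^{O(r)}$ choices for $E$, for the ideal $W$, for the homomorphism $H\to\Aut(E)^r$, and for the restrictions of $\phi$ and $\sigma$ to the socles of $G$ and $C$. These determine the enlargement. So $s_{\Gamma_3}(n)\le n^{O(1)}$.

For the lower bound, define an involution $c$ of the $506$ octads. It sends $O$ to the symmetric difference $O\triangle O_1$ if $|O\cap O_1|=4$, and fixes $O$ otherwise. It commutes with $H_1=A_8$. Take $G=S_{506}^{\Z/r}$ with $H$ diagonal, and let $\phi$ permute the coordinates as in (\ref{dihedral}). Let $C$ consist of the elements whose $0$-coordinate fixes $O_1$. Choose $c_j=c_{-j}\in\{1,c\}$ with $c_0=1$, and put
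$$\sigma(g)_j=c_j\,g_{-j}\,c_j\qquad(g\in C).$$
As in (b), this is an enlargement. An isomorphism between two of them fixes $\omega_0$, and hence every component. It also fixes $H$, which has trivial centralizer in $S_{506}$, so it is the identity. We obtain $2^{\lfloor r/2\rfloor}$ overlattices of index at most $(506!)^r$.
\end{proof}

\paragraph{2.5.}
It remains to count submodules. Leading terms were used to study generators of submodules of induced modules in \cite{BKR}. The use of a middle layer in (b) below follows \cite{KN}.

\begin{lem}\label{sub}
\begin{enumerate}
\item[(a)] For a transitive group on a set $\Omega$ of size $r\ge2$, the module $V=\F_2^\Omega$ has at most $2^{O(r^2/\log r)}$ submodules.
\item[(b)] For each $r=2^m$, a nonabelian free group has a quotient $P$ of order $r$ such that $\F_2P$ has at least $2^{r^2/(\log r)^{1+o(1)}}$ submodules.
\end{enumerate}
\end{lem}

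\begin{proof}
(a) If a prime power $q^a$ divides $r$, then all orbits of a Sylow $q$-subgroup have length at least $q^a$. Suppose first that the odd part of $r$ is at least $\sqrt r$. Since $\operatorname{lcm}(1,\dots,x)\le e^{O(x)}$, some odd prime power $q^a\ge c\log r$ divides $r$. By Maschke's theorem every submodule is the image of an endomorphism commuting with a fixed Sylow $q$-subgroup. These endomorphisms form a space of dimension at most $r^2/q^a$, as required.

Otherwise a Sylow $2$-subgroup $P$ has all orbits of length at least $\sqrt r$, and we count $P$-submodules. Take a chief series $P=P_0>P_1>\dots>P_N=1$ and elements $g_j\in P_{j-1}\setminus P_j$. For a $P$-orbit $O$, let $J_O$ be the set of $j$ for which each $P_{j-1}$-orbit in $O$ splits into two $P_j$-orbits. Then $|J_O|=\log_2|O|$. For $j\in J_O$, choose $x_j:O\to\F_2$ constant on $P_j$-orbits and nonconstant on each $P_{j-1}$-orbit.

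The monomials $x_O^a=\prod_{j\in a}x_j$, for $a\subset J_O$, extended by zero outside $O$, form a basis of $V$. Give $x_O^a$ the weight $\epsilon_O+\sum_{j\in a}3^j$, with distinct numbers $\epsilon_O\in(0,1)$. All weights are then distinct. The element $g_j$ fixes $x_i$ for $i<j$ and adds $1$ to $x_j$. For $i>j$ it adds to $x_i$ a polynomial in the earlier variables. So $g_j-1$ lowers weights by at least $3^j$, and on the associated graded space it induces the derivative $\partial_j=\partial/\partial x_j$.

It follows that the set $\mathcal L$ of leading monomials of a submodule $W$ is closed downwards in each cube $2^{J_O}$. There are at most $2^r$ choices for $\mathcal L$; fix one. Then $W$ is determined by its reduced echelon basis, in which the vector with leading term $x_O^a\in\mathcal L$ has a coefficient $c_{ab}$ at each $x_{O'}^b\notin\mathcal L$. Call such a pair of monomials \emph{special} if
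\begin{enumerate}
\item[(1)] $x_{O'}^{b\setminus j}\in\mathcal L$ whenever $j\in b\setminus a$;
\item[(2)] $x_O^{a\cup j}\notin\mathcal L$ whenever $j\in J_O\setminus a$ and $j\notin J_{O'}\setminus b$.
\end{enumerate}

We claim that the coefficients at special pairs determine $W$. Let $W'\ne W$ have the same set $\mathcal L$. The nonzero homomorphism $W\to V/W'$ has matrix $(c_{ab}-c'_{ab})$. Keep only the nonzero entries that lower the weight least. This gives a nonzero homogeneous map $\theta:\gr W\to\gr V/\gr W'$ commuting with all $\partial_j$. Say $\theta(x_O^a)=x_{O'}^b$, so that $c_{ab}\ne c'_{ab}$. Applying $\partial_j$ gives (1). If $j\in J_O\setminus a$ and $x_O^{a\cup j}\in\mathcal L$, then $x_{O'}^b=\partial_j\theta(x_O^{a\cup j})$, so $j\in J_{O'}\setminus b$. This gives (2) and proves the claim.

Fix $O$ and $O'$, and choose $a$ and $b$ uniformly and independently. Each $j\in J_{O'}$ meets the hypothesis of (1) with probability at least $1/4$, independently over $j$. The same holds for $j\in J_O$ and (2). By Chebyshev's inequality, outside an event of probability $O(1/\log r)$, at least one eighth of the indices qualify in each case. If such a pair is special, then at each of $a$ and $b$ at least one eighth of the edges of the cube cross the boundary of $\mathcal L$.

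A down-set $\mathcal D$ in the $k$-cube has $\sum_{a\in\mathcal D}(k-2|a|)\le2^k\sqrt k$ boundary edges. So these two independent conditions on $a$ and $b$ each have probability $O(1/\sqrt{\log r})$. Hence there are $O(r^2/\log r)$ special pairs, and (a) follows.

(b) Let $\eta_m$ be the largest number such that, for some quotient $P$ of order $2^m$, the module $\F_2P$ has a section of dimension $\eta_m2^m$ with trivial action. Put $m'=\lceil\log_2m\rceil$, and take an optimal quotient $P'$ of order $2^{m'}$. Its kernel is free of rank at least $m$. Since $P'$ is a $2$-group, there is a quotient $P$ that is an extension of $P'$ by an elementary abelian normal subgroup $B$ of rank $k=m-m'$.

The middle layer of the augmentation filtration of $\F_2B$ is a trivial module of dimension $s=\binom{k}{\lfloor k/2\rfloor}\ge2^k/(2\sqrt m)$. Inducing to $P$ gives a section $(\F_2P')^s$ of $\F_2P$. Thus $\eta_m\ge\eta_{m'}/(2\sqrt m)$. Applying this twice, and then the trivial bound $\eta_j\ge2^{-j}$, gives $\eta_m\ge m^{-1/2-o(1)}$. Finally, a trivial section of dimension $w$ yields at least $2^{\lfloor w^2/4\rfloor}$ submodules.
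\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Theorem \ref{classify} gives the assertions on $\Gamma_1$ and $\Gamma_3$. In the other cases the logarithm of the index is comparable to $r-1$, where $r=|\Omega|$.

The free group of rank $10$ has between $(r!)^9$ and $(r!)^{10}$ subgroups of index $r$. For the lower bound, let one generator act as a fixed $r$-cycle. So $\Gamma_4$ has type $n^{\log\log n}$.

For $\Gamma_2$, by (\ref{dihedral}), the modules $W$ correspond to the self-reciprocal divisors of $1+x+\dots+x^{r-1}$ in $\F_2[x]$. This polynomial has $O(\sqrt r)$ distinct irreducible factors of degree at most $\frac12\log_2r$. It has at most $2r/\log_2r$ other factors, counted with multiplicity. So it has $2^{O(r/\log r)}$ divisors. For $r=2^m-1$ it is squarefree and its irreducible factors have degree at most $m$. It then has at least $2^{(r-1)/2m}$ self-reciprocal divisors. Hence $\Gamma_2$ has type $n^{1/\log\log n}$.

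For $\Gamma_5$ there are at most $(r!)^{10}$ choices of $(\Omega,\omega_0)$, and Lemma \ref{sub}(a) gives the upper bound $n^{O(\log n/\log\log n)}$. For the lower bound, take $\Omega=P$ from Lemma \ref{sub}(b), with $\sigma$ acting trivially. Every nonzero submodule contains the constants, since $P$ is a $2$-group.
\end{proof}

\noindent\textit{Remark.}
Together with bounded growth and $n^{\log n}$, we now have seven types of overlattice growth. We do not know whether there are others, and we have not determined the $o(1)$ term for $\Gamma_5$. Theorem \ref{A}(b) does not cover trees with vertices of valency $1$ or $2$. Its criterion is a finite check for each graph, but we have not determined for which prime valencies, if any, a regular or biregular graph without a mixed colouring exists.

\end{document}
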